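\documentclass{siamart171218}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\db}{\bar\partial}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{A universal bound and sharp asymptotics for Zolotarev numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Zolotarev numbers of two disjoint continua satisfy $Z_n(E,F)\ge h^{-n}$, where $h=\exp(1/\capa(E,F))$. By solving a weighted $\db$-problem, we prove that $Z_n(E,F)\le C_0h^{-n}$ for every $n$, with an absolute constant $C_0$ and no regularity assumption. When $E$ and $F$ are bounded by rectifiable Jordan curves, we show that $h^nZ_n(E,F)\to1$. This limit can fail without rectifiability. As an application, the Widom factors of all planar continua are bounded by $C_0$, which answers a question of Pommerenke.
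\end{abstract}

\section{Introduction}\label{sec:intro}
For disjoint closed subsets $E$ and $F$ of the Riemann sphere $\Ch$, the $n$th Zolotarev number is
\[
Z_n(E,F)=\inf_{r\in\mathcal R_{n,n}}\frac{\sup_{z\in E}|r(z)|}{\inf_{z\in F}|r(z)|},\qquad n\ge0,
\]
where $\mathcal R_{n,n}$ consists of the rational functions of degree at most $n$. These numbers control the singular values of matrices with displacement structure and the error of the alternating direction implicit (ADI) method~\cite{BT,TW}. We mostly take $E$ and $F$ to be \emph{continua}, meaning compact connected sets with more than one point.

Gonchar~\cite{Go} proved that
\begin{equation}\label{eq:lower}
Z_n(E,F)\ge h^{-n},\qquad \lim_{n\to\infty}Z_n(E,F)^{1/n}=h^{-1},\qquad h=\exp\left(\frac1{\capa(E,F)}\right),
\end{equation}
where $\capa(E,F)$ is the condenser capacity. What remains to be understood is the ratio $h^nZ_n(E,F)$. It equals $1$ for two disks~\cite{St}. For two real intervals it is at most $4$ and tends to $4$~\cite{BT}. For more general sets, Ganelius~\cite{Ga} used Faber rational functions to bound it by $4000n^2$. Rubin, Townsend, and Wilber~\cite{RTW} refined his analysis. Their main theorem states that, for closed Jordan domains with rectifiable boundaries,
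\begin{equation}\label{eq:RTW}
Z_n(E,F)\le(2{\rm Rot}(E)+1)(2{\rm Rot}(F)+1)h^{-n}+\mathcal O(h^{-2n}),\qquad n\to\infty,
\end{equation}
where ${\rm Rot}\ge1$ is the total rotation of the boundary divided by $2\pi$. The constant in~\cref{eq:RTW} is $9$ for convex sets, and it can be infinite for rectifiable boundaries. We know of no later improvement for general sets.

\subsection{Main theorems}
Our first result holds in every degree, with a constant that does not depend on the sets.

\begin{theorem}\label{thm:A}
There is an absolute constant $C_0$ such that any two disjoint continua $E,F\subset\Ch$ satisfy
\[
h^{-n}\le Z_n(E,F)\le C_0h^{-n},\qquad n\ge0.
\]
\end{theorem}

Our second result replaces the constant in~\cref{eq:RTW} by the optimal one, under the same hypothesis.

\begin{theorem}\label{thm:B}
Let $E,F\subset\Ch$ be disjoint closed Jordan domains whose boundaries are rectifiable in the spherical metric. Then
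\[
\lim_{n\to\infty}h^nZ_n(E,F)=1.
\]
\end{theorem}

The conclusion of \cref{thm:B} fails for some pairs of Jordan domains (see \cref{prop:julia}). We have not computed a numerical value for $C_0$, and we do not know the best one; the example of two intervals shows that it is at least $4$. We also give no rate in \cref{thm:B}. The explicit estimates in~\cite{RTW} therefore remain useful when a numerical bound is needed for a given $n$.

\subsection{Related work}
The polynomial counterpart of $h^nZ_n(E,F)$ is the Widom factor of a compact set $K\subset\C$,
\[
\mathcal W_n(K)=\capa(K)^{-n}\min\bigl\{\textstyle\sup_K|p| : p\text{ monic of degree }n\bigr\}\ge1.
\]
For a continuum it is known that $\mathcal W_n(K)=\mathcal O(\log n)$, and for a quasidisk that $\mathcal W_n(K)=\mathcal O(1)$~\cite{An16,An17,AN}. Pommerenke asked whether the Widom factors of every continuum are bounded; see~\cite{Ba,La} for recent discussions of this open problem. Mi\~na-D\'iaz, Rubin, and Wennman~\cite{MRW} proved that $\mathcal W_n\to1$ for piecewise Dini-smooth Jordan curves. In \cref{sec:apps} we answer Pommerenke's question and extend this limit to all rectifiable Jordan curves.

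Several of our tools are borrowed. Passing from an approximate sign function to a bound on $Z_n$ is the equivalence of Zolotarev's third and fourth problems~\cite{IT}. The maximum principle in \cref{lem:dbar} follows Berndtsson~\cite{Be}. The kernel in \cref{sec:kernel} is a condenser version of Dzyadyk's polynomial kernels~\cite{DS}. Damping a power of the conformal map near bad boundary points is the idea behind the weighted Faber polynomials of~\cite{MRW}. The main new step is the construction of a weight from an obstacle problem in \cref{sec:weight}.

\subsection{Conformal coordinates}
Let $E$ and $F$ be disjoint continua. Exactly one component $\Omega$ of $\Ch\setminus(E\cup F)$ borders both sets, and it is doubly connected. Replacing $E$ and $F$ by the two components of $\Ch\setminus\Omega$ preserves $h$ and does not decrease $Z_n$. We therefore assume that $\Omega=\Ch\setminus(E\cup F)$. Let $\Phi:\Omega\to\{1<|w|<h\}$ be conformal, with $|\Phi|\to1$ at $E$, and let $\Psi=\Phi^{-1}$. For $n\ge1$ put
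\[
T=n\log h,\qquad \psi(s)=\Psi(e^{s/n}),\qquad s=x+iy,\quad 0<x<T.
\]
We use $z=\psi(s)$ to identify functions on $\Omega$ with functions of $s$ that are \emph{periodic}, which always means of period $2\pi in$. For example, $\Phi^n=e^s$. The function $x=x(z)$ extends continuously to $\Ch$, with $x=0$ on $E$ and $x=T$ on $F$. For $0<a<T$ we write
\[
D_a=\{z:x(z)<a\},\qquad \Gamma_a=\partial D_a,\qquad \langle u\rangle(x)=\frac1{2\pi n}\int_0^{2\pi n}u(x+iy)\,dy.
\]
If $u$ is harmonic, then $\langle u\rangle$ is affine. Interchanging $E$ and $F$ replaces $s$ by $T-s$.

Both $Z_n$ and $h$ are M\"obius invariant, so for constructions attached to $E$ we assume that $\infty\in F$. Then $\psi$ is holomorphic and univalent in the disk about $s$ of radius $d(s)=\min\{x,T-x,n\}$. The theorems of Bieberbach and Koebe~\cite[Ch.~1]{Po} give
\begin{gather}
|\psi''(s)/\psi'(s)|\le4/d(s),\label{eq:K1}\\
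|\psi(s)-z|\ge\tfrac14\rho|\psi'(s)|\qquad\text{if }\rho\le d(s)\text{ and }|x(z)-\re s|\ge\rho.\label{eq:K2}
\end{gather}

\subsection{Paper summary}
\Cref{sec:construct} builds a rational function out of two $\db$-problems, one for each set. We prove \cref{thm:A} in \cref{sec:A} and \cref{thm:B} in \cref{sec:B}; these two sections are independent. \Cref{sec:other} treats disconnected sets and nonrectifiable boundaries, and \cref{sec:apps} contains applications.

\section{Constructing the rational function}\label{sec:construct}
If $\Phi$ is a M\"obius map and $G=h^{-n/2}\Phi^n$, then $1/(1+G)$ is a rational function of degree $n$ that is close to $1$ on $E$ and to $0$ on $F$. In general, we modify $G$, cut it off near $E$ and $F$, and correct the resulting error.

Assume that $T\ge10$. Fix a smooth nondecreasing function $\chi$ on $\mathbb R$ that equals $0$ near $(-\infty,2]$ and $1$ near $[3,\infty)$. We regard $\chi=\chi(x)$ and $\chi^*=\chi(T-x)$ as functions on $\Ch$. The forms $\db\chi$ and $\db\chi^*$ have compact support in the bands
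\[
S=\{2<x<3\},\qquad S^*=\{T-3<x<T-2\}.
\]

\begin{definition}
A function $G$ that is holomorphic near $\overline S$ is \emph{$(\gamma_0,\gamma,\delta)$-admissible at $E$} if $|G|\le\delta$ on $S$ and the following holds. For every smooth $g$ on $S$ with $|g|\le1$, the equation $\db v=gG\,\db\chi$ has a smooth solution in $D_{T-2}$ such that
\[
|v|\le\delta\ \text{ in }D_{T-2},\qquad |v|\le\gamma\ \text{ on }E,
\]
and for $g\equiv1$ this holds with $\gamma_0$ in place of $\gamma$. Admissibility at $F$ is defined by interchanging $E$ and $F$.
\end{definition}

\begin{lemma}\label{lem:glue}
Let $G$ be holomorphic and zero-free near $\{2\le x\le T-2\}$, with winding number $n$ as $y$ increases by $2\pi n$. Suppose that $G$ is $(\gamma_0,\gamma,\delta)$-admissible at $E$ and that $1/G$ is $(\gamma_0,\gamma,\delta)$-admissible at $F$. If $\delta\le1/8$ and $\kappa:=\gamma_0+5\delta\gamma<1/2$, then
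\[
Z_n(E,F)\le\left(\frac\kappa{1-\kappa}\right)^2.
\]
\end{lemma}
\begin{proof}
Define $f$ on $\Ch$ by
\[
f=\frac1{1+\chi G}\quad(x\le T/2),\qquad 1-f=\frac1{1+\chi^*/G}\quad(x\ge T/2).
\]
Then $f=1$ near $\{x\le2\}$, $f=0$ near $\{x\ge T-2\}$, and $f=1/(1+G)$ between the bands. Since $|G|<1$ on $\Gamma_3$ and $|G|>1$ on $\Gamma_{T-3}$, the argument principle shows that $f$ has exactly $n$ poles.

Put $m=f$ on $S$ and $m=1-f$ on $S^*$, so that $|m|\le8/7$ and $|m-1|\le8\delta/7$. We seek $v$ on $\{x<T-2\}$ and $v^*$ on $\{x>2\}$ with
\begin{equation}\label{eq:system}
\db v=m(1+v+v^*)G\,\db\chi,\qquad \db v^*=m(1+v+v^*)G^{-1}\db\chi^*.
\end{equation}
Given a bounded smooth function $g_k$ on $S\cup S^*$, let $v_k$ and $v_k^*$ be the solutions of $\db v_k=g_kG\,\db\chi$ and $\db v_k^*=g_kG^{-1}\db\chi^*$ supplied by admissibility and scaling. Take
\[
g_0=1,\qquad g_1=m-1+m(v_0+v_0^*),\qquad g_{k+1}=m(v_k+v_k^*)\quad(k\ge1).
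\]
Then $\|g_1\|_\infty\le24\delta/7$ and $\|g_{k+1}\|_\infty\le\frac27\|g_k\|_\infty$ for $k\ge1$. Hence $\sum_{k\ge1}\|g_k\|_\infty\le5\delta$. The series $v=\sum v_k$ and $v^*=\sum v_k^*$ converge uniformly and solve~\cref{eq:system} in the sense of distributions. Moreover, $|v|\le\kappa$ on $E$ and $|v^*|\le\kappa$ on $F$.

The function $r=f(1+v)-(1-f)v^*$ is defined on all of $\Ch$. Away from the poles of $f$ we have $\db f=-f^2G\,\db\chi+(1-f)^2G^{-1}\db\chi^*$, so~\cref{eq:system} gives
\[
\db r=(1+v+v^*)\db f+f\,\db v-(1-f)\db v^*=0.
\]
Thus $r$ is meromorphic with at most $n$ poles, and $(1-r)/r\in\mathcal R_{n,n}$. This last function equals $-v/(1+v)$ on $E$ and $-(1+v^*)/v^*$ on $F$.
\end{proof}

\section{Bounding the Zolotarev numbers of arbitrary continua}\label{sec:A}
In this section $T\ge10$, and all constants $C,c>0$ are absolute. We write $dA$ for area measure in the $z$-plane. In Steps 1--3 we assume that $\infty\in F$.

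\subsection{Step 1: A local estimate for the $\db$-equation}
\begin{lemma}\label{lem:dbar}
Let $D\subset\C$ be a bounded smooth domain. Let $\varphi,f\in C^\infty(\overline D)$, with $\varphi$ real, $\varphi_{z\bar z}>0$, and $|f|\le e^\varphi\varphi_{z\bar z}$. Then $v_{\bar z}=f$ has a smooth solution such that, for every nonnegative $\eta\in C_c^\infty(D)$,
\begin{equation}\label{eq:local}
\int\eta|v|^2e^{-2\varphi}\,dA\le\int\bigl(|\eta_{z\bar z}|+2\eta\varphi_{z\bar z}\bigr)\,dA.
\end{equation}
\end{lemma}
\begin{proof}
Let $\mathcal D=\partial_z-\varphi_z$ and $\mathcal D'=\partial_{\bar z}+\varphi_{\bar z}$, so that $\mathcal D\mathcal D'-\mathcal D'\mathcal D=2\varphi_{z\bar z}$. Consider the Dirichlet problem
\[
\mathcal D'\mathcal Da=e^{-\varphi}f\ \text{ in }D,\qquad a=0\ \text{ on }\partial D.
\]
Differentiating $(|a|^2)_z=\bar a\,\mathcal Da+a\,\overline{\mathcal D'a}$ shows that any solution satisfies
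\begin{equation}\label{eq:bochner}
(|a|^2)_{z\bar z}=|\mathcal Da|^2+|\mathcal D'a|^2+2\varphi_{z\bar z}|a|^2+2\re(e^{-\varphi}f\bar a).
\end{equation}
At a positive maximum of $|a|$ the left side is nonpositive, so $\varphi_{z\bar z}|a|\le e^{-\varphi}|f|$ there. In particular, the homogeneous problem has only the zero solution. The operator $\mathcal D'\mathcal D$ is $\Delta/4$ plus lower-order terms. The Fredholm alternative and elliptic regularity therefore give a solution $a\in C^\infty(\overline D)$, and we have just seen that $|a|\le1$.

Set $v=e^\varphi\mathcal Da$. Then $v_{\bar z}=e^\varphi\mathcal D'\mathcal Da=f$, and~\cref{eq:bochner} gives $|v|^2e^{-2\varphi}\le(|a|^2)_{z\bar z}+2\varphi_{z\bar z}$. Multiply by $\eta$ and integrate by parts.
\end{proof}

\subsection{Step 2: Constructing a subharmonic weight}\label{sec:weight}
The natural length scale at $\psi(s)$ is $|\psi'(s)|$. To obtain a bounded solution from~\cref{eq:local}, we would like a subharmonic $\varphi$ with $e^\varphi$ comparable to $|\psi'|$. We achieve this up to a defect whose mean is bounded. The only geometric input is the following estimate.

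\begin{lemma}\label{lem:energy}
There is a Lipschitz function $\theta$ on $\overline{D_{T-1}}$ such that
\[
\theta=\log|\psi'|-x/n\quad\text{for }1\le x\le T-1,\qquad \int_{D_{T-1}}|\nabla\theta|^2\,dA\le Cn.
\]
\end{lemma}
\begin{proof}
By conformal invariance, the Dirichlet integral over $\{1<x<T-1\}$ equals $2\pi n\int_1^{T-1}I(x)\,dx$, where $I=\langle|\psi''/\psi'-1/n|^2\rangle$. The tangent to the positively oriented Jordan curve $\Gamma_x$ turns by $2\pi$, so $\langle\psi''/\psi'\rangle=1/n$. By Parseval's identity and~\cref{eq:K1}, there are coefficients $c_k$ with
\[
I(x)=\sum_{k\ne0}|c_k|^2e^{2kx/n}\le\frac{16}{\min\{x,T-x,n\}^2}.
\]
The part of $[1,T-1]$ where $\min\{x,T-x\}\le n$ contributes at most $32$ to $\int I$. If $T>2n$, termwise integration shows that the rest contributes at most $\frac n2(I(n)+I(T-n))\le16$.

It remains to extend $\theta$ to $D_1$. Let $\lambda|dz|$ be the hyperbolic metric of curvature $-1$ in the simply connected domain $D_2$. Then $\Delta\log\lambda=\lambda^2$, and the theorems of Bieberbach and Koebe give
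\[
|\nabla\log\lambda|\le2\lambda,\qquad \tfrac12\le\lambda(z)\operatorname{dist}(z,\Gamma_2)\le2.
\]
For $1/2\le x\le1$ we have $|\psi'|/8\le\operatorname{dist}(\psi,\Gamma_2)\le C|\psi'|$ by~\cref{eq:K2} and~\cref{eq:K1}. Hence $c\le\lambda|\psi'|\le C$ there. On $D_1$ define
\[
\theta=-\log\lambda+(2x-1)_+\bigl(\log(\lambda|\psi'|)-x/n\bigr),
\]
where the second term is zero for $x\le1/2$. This matches the prescribed values on $\Gamma_1$. Since $|\nabla x|=1/|\psi'|$, it follows from~\cref{eq:K1} that $|\nabla\theta|\le C\lambda$ in $D_1$. Finally, Green's formula gives
\[
\int_{D_1}\lambda^2\,dA=\int_{D_1}\Delta\log\lambda\,dA\le2\int_{\Gamma_1}\lambda\,|dz|\le Cn.
\]
\end{proof}

\begin{lemma}\label{lem:obstacle}
Let $\Theta=\theta+(x-1)_+/8$. There is a nonnegative $U\in H_0^1(D_{T-1})$ such that $\Delta(\Theta-U)\ge0$ in the sense of distributions. In $\{1<x<T-1\}$, the function $U$ is harmonic and $\langle U\rangle\le C$.
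\end{lemma}
\begin{proof}
Let $U$ minimize $\int|\nabla(\Theta-U)|^2\,dA$ over the closed convex cone of nonnegative functions in $H_0^1(D_{T-1})$. Adding a small nonnegative test function to $U$ shows that $\Delta(\Theta-U)\ge0$.

The function $\Theta$ is harmonic in $\{1<x<T-1\}$. On any closed disk in this ring, replace $U$ by the harmonic function with the same boundary values. The result is still nonnegative, and it has smaller energy unless it equals $U$. Hence $U$ is harmonic in the ring.

The affine function $\langle U\rangle$ vanishes at $T-1$. Let $\mu\ge0$ be its value at $1$. Then
\[
\int\nabla(x-1)_+\cdot\nabla U\,dA=\int_1^{T-1}\!\!\int_0^{2\pi n}U_x\,dy\,dx=-2\pi n\mu.
\]
Comparing $U$ with $tU$ for $t$ near $1$ gives $\int\nabla(\Theta-U)\cdot\nabla U\,dA=0$. Therefore, by \cref{lem:energy},
\[
\frac{2\pi n\mu}8=\int\bigl(\nabla\theta\cdot\nabla U-|\nabla U|^2\bigr)\,dA\le\frac14\int|\nabla\theta|^2\,dA\le Cn.
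\]
\end{proof}

\subsection{Step 3: A uniform estimate for the $\db$-equation}
\begin{lemma}\label{lem:solve}
Let $U$ be as in \cref{lem:obstacle}. For every smooth $g$ on $S$ with $|g|\le1$, the equation $\db v=ge^{-U}\db\chi$ has a smooth solution in $D_{T-2}$ with $|v|\le Ce^{x/4}$.
\end{lemma}
\begin{proof}
Fix a smooth convex function $p$ on $\mathbb R$ such that $p=0$ on $(-\infty,1]$, $p'\le1/8$, $p''$ is bounded, and $p''>0$ on $[2,3]$. The function $\varphi=\Theta-U+p(x)$ has nonnegative Laplacian in $D_{T-1}$. In $\{1<x<T-1\}$ it is smooth, and
\begin{equation}\label{eq:weight}
e^\varphi\le|\psi'|e^{x/4},\qquad \varphi_{z\bar z}=\frac{p''(x)}{4|\psi'|^2}\le\frac C{|\psi'|^2},\qquad e^\varphi\varphi_{z\bar z}\ge\frac{ce^{-U}}{|\psi'|}\ \text{ on }S.
\end{equation}
Mollify $\varphi$ at scale $\epsilon$ and add $\epsilon|z|^2$. For small $\epsilon$, the new function is smooth and strictly subharmonic on $\overline{D_{T-3/2}}$. It satisfies the inequalities~\cref{eq:weight}, up to a factor of $2$, for $5/4\le x\le T-7/4$. We call it $\varphi$ again.

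Since $|\chi_{\bar z}|\le C/|\psi'|$, \cref{lem:dbar} applies in $D_{T-3/2}$ to a small absolute multiple of $ge^{-U}\chi_{\bar z}$. After rescaling, we obtain a solution $v$ that satisfies~\cref{eq:local} with an extra factor $C$.

Let $3/2\le\re s_0\le T-2$. Take $\eta$ to be a fixed bump function of $s-s_0$ that equals $1$ for $|s-s_0|\le1/8$ and $0$ for $|s-s_0|\ge1/4$. The right side of~\cref{eq:local} is conformally invariant, so it is at most $C$. As $dA=|\psi'|^2dx\,dy$, the first inequality in~\cref{eq:weight} gives
\[
\int_{|s-s_0|<1/8}|v|^2\,dx\,dy\le Ce^{\re s_0/2}.
\]
We also have $|v_{\bar s}|\le C$, because $U\ge0$. The Cauchy--Pompeiu formula, averaged over circles about $s_0$, now yields $|v(s_0)|\le Ce^{\re s_0/4}$. The bound in $D_{3/2}$ follows from the maximum principle, since $v$ is holomorphic in $D_2$.
\end{proof}

\subsection{Bounding the Zolotarev number}
\begin{proof}[Proof of \cref{thm:A}]
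Let $T\ge10$. Let $U$ be as above, and let $U^*$ be the corresponding function for the pair $(F,E)$. We regard both as functions of $s$ on $\{1<x<T-1\}$. Then $Y(s)=U(s)+U^*(T-\bar s)$ is nonnegative and harmonic, with $\langle Y\rangle\le C$.

Let $V$ be harmonic in $\{3/2<x<T/2\}$, with $V=C_1Y$ on $\Gamma_{3/2}$ and $V=0$ on $\Gamma_{T/2}$. Seen from a point $s=x+iy\in S$, the segment $\{3/2+it:|t-y|\le1\}$ has harmonic measure at least $c$. On this segment $Y\ge cY(s)$, by Harnack's inequality. We can therefore choose the absolute constant $C_1$ so that $V\ge Y$ on $S$.

Extend $V$ harmonically by $V(T-\bar s)=-V(s)$. We have $\langle V\rangle=\beta(T/2-x)$ with $0\le\beta\le C/T$. The harmonic function
\[
(1-\beta)(x-T/2)-V
\]
has mean $x-T/2$, so its conjugate increases by exactly $2\pi n$ over one period. It is therefore equal to $\log|G|$ for a single-valued, zero-free holomorphic function $G$ with winding number $n$. It is also odd under $s\mapsto T-\bar s$. Hence
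\[
|G|\le Ce^{-T/2}e^{-U}\ \text{ on }S,\qquad |1/G|\le Ce^{-T/2}e^{-U^*}\ \text{ on }S^*.
\]
By \cref{lem:solve}, $G$ is admissible at $E$ and $1/G$ is admissible at $F$, with $\gamma_0=\gamma=Ce^{-T/2}$ and $\delta=Ce^{-T/4}$. If $T$ exceeds an absolute constant $T_0\ge10$, then \cref{lem:glue} gives $Z_n\le Ce^{-T}=Ch^{-n}$. If $T\le T_0$, then $Z_n\le1\le e^{T_0}h^{-n}$. The lower bound is~\cref{eq:lower}.
\end{proof}

\section{The sharp constant for rectifiable boundaries}\label{sec:B}
Now fix $E$ and $F$ as in \cref{thm:B}, and let $n$ be large. Constants $C$ may depend on $E$ and $F$, but not on $n$ or on the parameters $\epsilon,\eta,M,L$ below. In Steps 1--3 we assume that $\infty\in F$. We divide $S$ into the cells
\[
S_j=\{s\in S:y\in I_j\},\qquad I_j=[2\pi j,2\pi(j+1)).
\]
There are $n$ cells in a period. By~\cref{eq:K1}, the oscillation of $\log|\psi'|$ on a cell is at most $C$. Integrals over $S$ are taken over one period.

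\subsection{Step 1: A localized Cauchy kernel}\label{sec:kernel}
Let $J(t)$ be the multiple of the entire function $(\sinh(t/224)/t)^{28}$ for which $\int_{\mathbb R}J(iy)\,dy=1$. Then
\begin{equation}\label{eq:J}
|J(t)|\le Ce^{|\re t|/8}(1+|t|)^{-28}.
\end{equation}
For $s\in S$ and $z\in D_{T-2}$, choose $a$ with $x(z)<a<T$ and define
\[
Q(s,z)=\frac1i\int_{\re\sigma=a}J(\sigma-s)\frac{\psi(\sigma)-\psi(s)}{\psi(\sigma)-z}\,d\sigma,\qquad k(s,z)=\frac{\psi'(s)Q(s,z)^2}{z-\psi(s)}.
\]
By Cauchy's theorem, $Q$ does not depend on $a$. It is periodic in $s$ and holomorphic in $z$, and $Q(s,\psi(s))=1$. So $k$ differs from the Cauchy kernel $\psi'(s)/(z-\psi(s))$ by a function holomorphic in $z$. It follows that, for bounded smooth $B$ on $S$,
\begin{equation}\label{eq:KB}
\mathcal KB(z)=\frac1{2\pi}\int_Sk(s,z)B(s)e^s\chi'(x)\,dx\,dy
\end{equation}
solves $\db(\mathcal KB)=Be^s\,\db\chi$ in $D_{T-2}$. Put
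\[
\alpha(s,z)=\frac{|\psi'(s)|}{|\psi(s)-z|},\qquad \omega(s)=\bigl(1+\bigl|\log|n\psi'(s)|\bigr|\bigr)^{-2}.
\]

\begin{lemma}\label{lem:kernel}
For $z\in D_{T-2}$ we have $|\mathcal KB(z)|\le Cne^{x(z)/4}\sup_S|B|$. For $z\in E$ we have
\begin{equation}\label{eq:packing}
|k(s,z)|\le C\alpha(s,z)^3,\qquad \int_S\alpha(s,z)^3\omega(s)\,dx\,dy\le C.
\end{equation}
\end{lemma}
\begin{proof}
Let $s$ and $\sigma$ have real parts in $[1,T-1]$, and put $R=1+|\sigma-s|$. We claim that $|\psi'(\sigma)/\psi'(s)|\le CR^8$. By periodicity we may assume that $|\im(\sigma-s)|\le\pi n$. Then $\ell=\min\{R,T/2,n\}$ satisfies $R\le C\ell$. Move $s$ and $\sigma$ horizontally to the nearest points of $\{\ell\le x\le T-\ell\}$, and join these points by a segment. The integral of $1/d$ along the resulting path is at most $2\log R+R/\ell$, so~\cref{eq:K1} proves the claim.

Now take $s\in S$ and $\re\sigma=a=x(z)+1$. The claim and~\cref{eq:K2} give
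\[
|\psi(\sigma)-\psi(s)|\le CR^9|\psi'(s)|\le CR^{17}|\psi(\sigma)-z|.
\]
Hence also $|\psi(s)-z|\le CR^{17}|\psi(\sigma)-z|$, and so
\begin{equation}\label{eq:dominate}
\left|\frac{\psi(\sigma)-\psi(s)}{\psi(\sigma)-z}\right|\le CR^{26}\min\{1,\alpha(s,z)\}.
\end{equation}
Together with~\cref{eq:J}, this gives $|k|\le Ce^{x(z)/4}\min\{\alpha,\alpha^3\}$.

On $S_j$, the function $|\psi'|$ is comparable to a constant $\rho_j$, and $\psi(S_j)$ has area at most $C\rho_j^2$. Thus
\[
\int_{S_j}\alpha\,dx\,dy\le\frac C{\rho_j}\int_{\psi(S_j)}\frac{dA(\zeta)}{|\zeta-z|}\le C,
\]
which proves the bound on $\mathcal KB$.

Finally, let $z\in E$ and $\rho=e^l/n$ with $l\in\mathbb Z$. By~\cref{eq:K2}, the integral of $\alpha^3$ over the part of $S$ where $\rho\le|\psi'|<e\rho$ is at most
\[
\int_{|\zeta-z|\ge\rho/4}\frac{e\rho}{|\zeta-z|^3}\,dA(\zeta)=8\pi e.
\]
On this part $\omega\le C(1+|l|)^{-2}$. Summing over $l$ completes the proof.
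\end{proof}

\subsection{Step 2: Using rectifiability}
Let $\psi_1(s)=\Psi(e^s)$, so that $\psi(s)=\psi_1(s/n)$. By Carath\'eodory's theorem, $\Psi$ extends continuously and injectively to the unit circle.

\begin{lemma}\label{lem:rect}
For $0<x\le T/2$ we have $\langle|\log|n\psi'||\rangle\le C$. Moreover, for each $\eta>0$ there are $M\ge1$ and a $2\pi$-periodic set $P\subset\mathbb R$, with $|[0,2\pi)\setminus P|\le2\pi\eta$, such that the quotient
\[
b(t,s)=\frac{\psi_1(it+s)-\psi_1(it)}s,\qquad 0\le\re s\le\tfrac12\log h,\quad|\im s|\le\pi,\quad s\ne0,
\]
satisfies $M^{-1}\le|b(t,s)|\le M$ for $t\in P$, and tends to a limit $b(t)$ as $s\to0$, uniformly for $t\in P$.
\end{lemma}
\begin{proof}
Let $m$ be a M\"obius map with its pole in the interior of $E$. Let $f$ map the unit disk conformally onto $m(\Ch\setminus E)$. By the Riesz--Privalov theorem~\cite[Sec.~6.3]{Po}, $f'$ lies in the Hardy space $H^1$, and $f$ has a finite nonzero derivative along the circle at almost every point $w_0$. At such a point, $(f(w)-f(w_0))/(w-w_0)$ belongs to the Hardy space $H^{1/2}$ and has continuous boundary values. By Smirnov's theorem~\cite[Thm.~2.11]{Du}, a Hardy space function with bounded boundary values is bounded. So this quotient is a Poisson integral, and it is continuous on the closed disk.

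The map $\phi=f^{-1}\circ m\circ\Psi$ extends conformally across the unit circle by reflection. Since $\Psi=m^{-1}\circ f\circ\phi$, the limit $b(t)$ exists and is nonzero for almost every $t$. For each such $t$, continuity and injectivity show that $|b(t,\cdot)|$ is bounded above and away from zero. Egorov's theorem now provides $P$ and $M$.

The function $|f'|$ has a harmonic majorant, and hence so does $|f'\circ\phi|$. Therefore the means of $|\psi_1'|$ on the lines $0<\re s\le\frac12\log h$ are bounded. The means of the harmonic function $\log|\psi_1'|$ are affine, so they are bounded too. The first assertion follows from $|\log a|\le2a-\log a$ and $n\psi'(s)=\psi_1'(s/n)$.
\end{proof}

\subsection{Step 3: Bounding the solution on $\mathbf E$}
\begin{lemma}\label{lem:sharp}
Let $0<\epsilon<1/10$. For all large $n$ there is a function $W$ on $\{x>-1/\epsilon\}$, with a periodic holomorphic logarithm, such that:
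\begin{enumerate}
\item[(i)] $|W|\le1$, and $|W|\ge(1+\epsilon)^{-1}$ for $x\ge T/2$;
\item[(ii)] if $B$ is periodic and holomorphic in $\{|x|<1/\epsilon\}$ and $|B|\le|W|$ there, then $|\mathcal KB|\le1+C\epsilon$ on $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{The weight.} Take $P$ and $M$ from \cref{lem:rect}, with $\eta$ to be chosen. Call $S_j$ \emph{good} if $I_j$ meets $nP$, and \emph{bad} otherwise. At most $\eta n$ cells in a period are bad. Let $\ell_j=\sup_{S_j}\log(1/(\epsilon\omega))$. Since $\log(1/\omega)\le2|\log|n\psi'||^{1/2}$, \cref{lem:rect} and the Cauchy--Schwarz inequality give
\[
\frac1n\sum_{\substack{0\le j<n\\ S_j\text{ bad}}}\ell_j\le\eta\log(1/\epsilon)+C\sqrt\eta.
\]
Let $V$ be the Poisson integral in $\{x>-1/\epsilon\}$ of the function that equals $C_2\ell_j/\epsilon$ for $y\in I_j$ with $S_j$ bad, and zero elsewhere. The boundary segment with $y\in I_j$ has harmonic measure at least $c\epsilon$ when seen from $S_j$. So for a suitable absolute constant $C_2$, we have $V\ge\ell_j$ on each bad cell $S_j$.

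The mean $\langle V\rangle$ is constant, and it tends to zero with $\eta$, uniformly in $n$. Harnack's inequality in the variable $e^{-(s+1/\epsilon)/n}$ gives $V\le C\langle V\rangle$ for $x\ge T/2$. Fix $\eta$, independently of $n$, so that this bound is at most $\log(1+\epsilon)$. As $\langle V\rangle$ is constant, $V$ has a periodic conjugate $\widetilde V$. Then $W=e^{-V-i\widetilde V}$ satisfies (i), and $|W|\le\epsilon\omega$ on the bad cells.

\emph{Bad cells and distant good cells.} By the maximum principle, it suffices to prove (ii) at a point $z=\psi(iy_0)\in\partial E$. We integrate in~\cref{eq:KB} over $|y-y_0|\le\pi n$. By~\cref{eq:packing}, the bad cells contribute at most $C\epsilon$.

Suppose that $s$ lies in a good cell $S_j$, and choose $t\in P$ with $nt\in I_j$. On the unit disk about $s$ we have $|\psi-\psi(int)|\le11M/n$. Cauchy's estimate and the lower bound on $|b(t,\cdot)|$ give
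\[
|\psi'(s)|\le\frac{11M}n,\qquad |\psi(s)-z|\ge\frac{|y-y_0|-2\pi}{Mn}-\frac{11M}n.
\]
Since also $\alpha\le4$, we get $\alpha(s,z)\le C_M/(1+|y-y_0|)$, where $C_M$ depends only on $M$. We can therefore fix $L\ge1/\epsilon$, independent of $n$, $y_0$, and $B$, so that the parts of the good cells with $|y-y_0|>L$ contribute at most $\epsilon$. If no good cell meets $\{|y-y_0|\le L\}$, then $|\mathcal KB(z)|\le C\epsilon$ and we are done.

\emph{Nearby good cells.} Otherwise there is a $t\in P$ with $|nt-y_0|\le L+2\pi$. By \cref{lem:rect},
\[
\frac n{b(t)}\bigl(\psi(iy_0+s)-z\bigr)\longrightarrow s\qquad(n\to\infty),
\]
uniformly on bounded subsets of $\{\re s\ge0\}$ and uniformly over all such $y_0$ and $t$. The derivatives converge locally uniformly in $\{\re s>0\}$. By~\cref{eq:J} and~\cref{eq:dominate}, we may pass to the limit in the integral that defines $Q$. We obtain
\[
k(iy_0+s,z)\longrightarrow-\frac{q(s)^2}s,\qquad q(s)=\frac1i\int_{\re\sigma=1}J(\sigma-s)\frac{\sigma-s}\sigma\,d\sigma,
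\]
uniformly for $2<x<3$ and $|y|\le L$, and again uniformly in $y_0$. The function $q$ is entire, with $q(0)=1$. Since $1+|s|\le2|\sigma|(1+|\sigma-s|)$ on the line of integration,
\begin{equation}\label{eq:q}
|q(s)|\le Ce^{|\re s|/8}(1+|s|)^{-1}.
\end{equation}

For large $n$, replacing $k$ by its limit on the nearby good cells causes an error of at most $\epsilon$. We then extend the integral of the limiting kernel to the whole band. By~\cref{eq:q}, this costs at most $C\epsilon$, because $|B|\le\epsilon$ on the bad cells and $L\ge1/\epsilon$. Next, Cauchy's estimate gives $|B'|\le2\epsilon$ for $0\le x\le3$, so $|B(iy_0+s)-B(iy_0)|\le2\epsilon|s|$. Using~\cref{eq:q} once more, we find that
\[
\left|\mathcal KB(z)+e^{iy_0}B(iy_0)\int_2^3\chi'(x)\left(\frac1{2\pi i}\int_{\re s=x}\frac{q(s)^2e^s}s\,ds\right)dx\right|\le C\epsilon.
\]
In the inner integral, \cref{eq:q} allows us to move the line to $\re s=-\infty$. Its value is thus the residue $q(0)^2=1$. Hence $|\mathcal KB(z)|\le|B(iy_0)|+C\epsilon\le1+C\epsilon$.
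\end{proof}

\subsection{Bounding the Zolotarev number}
\begin{proof}[Proof of \cref{thm:B}]
Fix $\epsilon\in(0,1/10)$, and let $n$ be large. Let $W$ and $W^*$ be the functions of \cref{lem:sharp} for the pairs $(E,F)$ and $(F,E)$, each in its own strip coordinate. The function
\[
G(s)=e^{s-T/2}\frac{W(s)}{W^*(T-s)}
\]
is zero-free and has winding number $n$. Once $T/2>1/\epsilon$, property (i) shows that $G=(1+\epsilon)e^{-T/2}Be^s$ with $B$ as in (ii). By \cref{lem:kernel,lem:sharp}, $G$ is admissible at $E$ with
\[
\gamma_0=(1+C\epsilon)e^{-T/2},\qquad\gamma=Cne^{-T/2},\qquad\delta=Cne^{-T/4}.
\]
By symmetry, the same holds for $1/G$ at $F$. Since $T=n\log h$, we have $\delta\to0$ and $\delta\gamma=o(e^{-T/2})$. \Cref{lem:glue} gives $\limsup h^nZ_n\le(1+C\epsilon)^2$. Let $\epsilon\to0$ and use~\cref{eq:lower}.
\end{proof}

\section{Other cases}\label{sec:other}
To treat other sets, we first extract a polynomial from a rational function. For a measure $\nu$, write $L_\nu(z)=\int\log|z-t|\,d\nu(t)$.

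\subsection{From rational functions to polynomials}
Let $D$ be a bounded Jordan domain with analytic boundary, and let $K\subset D$ be a continuum with connected complement. Let $h$ and $\Phi$ belong to the pair $(K,\Ch\setminus D)$. Extend $u=\log|\Phi|$ by $0$ on $K$ and by $\log h$ outside $D$. Then $u-\log h=L_\mu-L_{\mu'}$, where the probability measures $\mu$ on $K$ and $\mu'$ on $\partial D$ form the equilibrium distribution of the condenser~\cite[Ch.~VIII]{SaT}.

\begin{lemma}\label{lem:poly}
Suppose that $Z_n(K,\Ch\setminus D)<h^{\tau-n}$. Then there are a monic polynomial $p$ of degree $n$ and a positive measure $\sigma$ of mass $\tau$ on $\partial D$ such that
\[
\log|p|\le(n-\tau)L_\mu+L_\sigma\quad\text{in }\C,
\]
with equality outside $D$.
\end{lemma}
\begin{proof}
Take $r\in\mathcal R_{n,n}$ with $|r|\ge1$ outside $D$ and $|r|\le h^{\tau-n}$ on $K$. Let $a_1,\dots,a_n\in D$ be its zeros, supplemented by arbitrary points if there are fewer than $n$. Put $p(z)=\prod_j(z-a_j)$ and $b=\sum_jg_D(\cdot,a_j)$, where $g_D$ is the Green function of $D$, extended by zero.

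The minimum principle gives $\log|r|+b\ge0$ in $D$, so $b\ge(n-\tau)\log h$ on $K$. Applying it again in $D\setminus K$ gives $b\ge(n-\tau)(\log h-u)$, with equality outside $D$. Let $\nu$ be the sum of the harmonic measures of $D$ at the points $a_j$. Comparing normal derivatives on $\partial D$ shows that $\sigma=\nu-(n-\tau)\mu'$ is a positive measure, and its mass is $\tau$. The lemma now follows from $\log|p|=L_\nu-b$.
\end{proof}

In particular, let $g_K$ be the Green function of $\Ch\setminus K$ with pole at infinity. For $h>1$ take $F_h=\{g_K\ge\log h\}\subset\Ch$ and $D=\Ch\setminus F_h$. Then $L_\mu=\log\capa(K)$ on $K$, and $\operatorname{diam}D\le4\capa(\overline D)=4h\capa(K)$. \Cref{lem:poly} gives $\mathcal W_n(K)\le(4h)^\tau$. Taking the infimum over $\tau$, we obtain
\begin{equation}\label{eq:WZ}
\mathcal W_n(K)\le\bigl(h^nZ_n(K,F_h)\bigr)^{1+\log4/\log h}.
\end{equation}

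\subsection{$\mathbf E$ and $\mathbf F$ have finitely many components}
\begin{theorem}\label{thm:finite}
Let $E$ and $F$ be disjoint, each a finite union of continua, and suppose that $\Omega=\Ch\setminus(E\cup F)$ is connected. Then $\sup_nh^nZ_n(E,F)<\infty$.
\end{theorem}
\begin{proof}
We may assume that $\infty\in\Omega$. Let $u$ be continuous on $\Ch$ and harmonic in $\Omega$, with $u=0$ on $E$ and $u=\log h$ on $F$. Then $u=L_{\mu_E}-L_{\mu_F}+u(\infty)$ for probability measures $\mu_E$ on $E$ and $\mu_F$ on $F$. On each component $K_j$ of $E\cup F$, write the restriction of $\mu_E+\mu_F$ as $m_j\mu_j$, where $\mu_j$ has mass one.

Level curves of $u$ close to the sets $K_j$ enclose bounded analytic Jordan domains $D^j\supset K_j$ with disjoint closures. The measure $\mu$ for the pair $(K_j,\Ch\setminus D^j)$ is $\mu_j$. By \cref{thm:A}, we can apply \cref{lem:poly} to this pair in degree $\lfloor nm_j\rfloor$, with $\tau$ independent of $n$. This gives polynomials $p_j$ with
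\[
\log|p_j|\le nm_jL_{\mu_j}+\mathcal O(1)\ \text{ on }K_j,\qquad \log|p_j|=nm_jL_{\mu_j}+\mathcal O(1)\ \text{ on }K_l,\quad l\ne j.
\]
The function $r=\prod_{K_j\subset E}p_j\big/\prod_{K_j\subset F}p_j$ lies in $\mathcal R_{n,n}$. The difference $\log|r|-n(u-u(\infty))$ is bounded above on $E$ and below on $F$, uniformly in $n$.
\end{proof}

\subsection{A boundary that is not rectifiable}
\begin{proposition}\label{prop:julia}
There are disjoint closed Jordan domains $E,F\subset\C$ with $\limsup_{n\to\infty}h^nZ_n(E,F)>1$.
\end{proposition}
\begin{proof}
The polynomial $z^2-1/2$ has an attracting fixed point. Its filled Julia set $K$ is therefore a closed Jordan domain, and $\capa(K)=1$~\cite{CG}. The set $K$ contains the other fixed point $\beta=(1+\sqrt3)/2$, as well as $-\beta$.

We use a standard averaging argument (compare~\cite{KB}). Let $P_k$ be the $k$th iterate of $z^2-1/2$, and let $p$ be monic of degree $2^k$. By Newton's identities, the average of $p-P_k$ over the roots of $P_k(z)=t$ is a constant $a$ that does not depend on $t$. For $t=\pm\beta$ these roots lie in $K$, so $\sup_K|p|\ge\max|a\pm\beta|\ge\beta$. Thus $\mathcal W_{2^k}(K)\ge\beta>1$ for every $k$. By~\cref{eq:WZ}, the pair $(K,F_h)$ has $\limsup h^nZ_n>1$. A M\"obius map moves both sets into $\C$.
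\end{proof}

\section{Applications}\label{sec:apps}
We give one application to polynomial approximation and one to numerical linear algebra.

\subsection{Bounding Widom factors}
\begin{corollary}
Let $K\subset\C$ be compact.
\begin{enumerate}
\item[(i)] If $K$ is a continuum, then $\mathcal W_n(K)\le C_0$ for all $n$.
\item[(ii)] If $K$ is a rectifiable Jordan curve, then $\mathcal W_n(K)\to1$.
\item[(iii)] If $K$ is a finite union of continua, then $\sup_n\mathcal W_n(K)<\infty$.
\end{enumerate}
\end{corollary}
\begin{proof}
Filling in the bounded components of $\C\setminus K$ does not change $\mathcal W_n(K)$. For (i), combine~\cref{eq:WZ} with \cref{thm:A} and let $h\to\infty$. For (ii), combine~\cref{eq:WZ} with \cref{thm:B} for a fixed $h$.

For (iii), construct the polynomials $p_j$ as in the proof of \cref{thm:finite}, using $g_K$ in place of $u$ and the equilibrium measure $\mu_K=\sum m_j\mu_j$. On $K$ we get
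\[
\sum_j\log|p_j|\le nL_{\mu_K}+\mathcal O(1)=n\log\capa(K)+\mathcal O(1).
\]
The product of the $p_j$ is monic of degree $n-\mathcal O(1)$. Multiplying it by a bounded power of $z$ completes the proof.
\end{proof}

\subsection{Singular values and the ADI method}
Let $A$ and $B$ be normal matrices whose spectra lie in disjoint continua $E$ and $F$. If $\operatorname{rank}(AX-XB)\le\nu$, then $\sigma_{j\nu+1}(X)\le Z_j(E,F)\|X\|_2$~\cite[Thm.~2.1]{BT}. \Cref{thm:A} turns this into
\[
\sigma_{j\nu+1}(X)\le C_0h^{-j}\|X\|_2.
\]
In particular, this holds with $\nu=1$ for every Cauchy matrix $(1/(x_k-y_l))$ with $x_k\in E$ and $y_l\in F$.

Similarly, $j$ steps of ADI with optimal shifts and zero initial guess solve $AX-XB=M$ with relative error at most $Z_j(E,F)$~\cite{RTW,TW}. A relative error of $\epsilon$ is therefore reached within $\lceil\capa(E,F)\log(C_0/\epsilon)\rceil$ steps. This count depends on the two sets only through their condenser capacity.

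\end{document}
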